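# Absolutely continuous spectrum for the Laplacian on every supercritical Galton–Watson tree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the graph Laplacian on a supercritical Galton–Watson tree has absolutely continuous spectrum, almost surely on survival, for every offspring law with finite mean. Earlier results required a concentrated offspring law. If the tree has no leaves, the adjacency operator also has absolutely continuous spectrum, and that of the normalized Laplacian fills the essential spectrum. For the Poisson tree, the adjacency operator has absolutely continuous spectrum whenever the mean degree is at least $5/2$. These results follow from an exact criterion that requires no regularity of the disorder.

## 1. Introduction

Breuer [Br] showed that spherically symmetric trees with sufficiently sparse branching have singular continuous spectrum. Singular spectrum turned out to be the rule under spherical symmetry. If the branching numbers are bounded, absolutely continuous (a.c.) spectrum forces them to be eventually periodic [BF]. Branching numbers chosen independently in each generation produce localization [DFS]. We study what happens when the symmetry is dropped and each vertex chooses its own branching number.

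Let $T$ be a Galton–Watson tree with root $o$, offspring law $(p_k)$ and mean $d\in(1,\infty)$. Let $A$ be its adjacency operator and $D$ its degree operator. Let $H$ be one of
$$A,\qquad L=D-A,\qquad \mathcal L=I-D^{-1/2}AD^{-1/2}.$$
These operators are almost surely essentially self-adjoint [BLS, KL]. There is a deterministic Borel set $\Sigma$ which, almost surely on survival, is an essential support of the a.c. spectrum of $H$ (Section 2). Thus $H$ has a.c. spectrum exactly when the Lebesgue measure $|\Sigma|$ is positive. Statements about $\Sigma$ are understood up to null sets.

### Previous results

Keller [Ke] proved $|\Sigma|>0$ for leafless trees close to a deterministic tree, and Bordenave [Bo] allowed leaves. The strongest existence theorem is due to Arras and Bordenave [AB], who require the offspring law to have small relative variance.

For $A$ on the Poisson tree, the local limit of Erdős–Rényi graphs, they obtain a.c. spectrum in $(-2\sqrt d,2\sqrt d)$ for sufficiently large $d$. As candidates for the true threshold they mention $d=e$ and the physics prediction $d\approx1.42$. In the other direction, Becker and Oltman [BO] proved that $A$ has no a.c. spectrum on slightly supercritical percolation clusters of regular trees.

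Aizenman and Warzel [AW] gave a non-perturbative criterion for a.c. spectrum in the Anderson model on a regular tree. It requires a random potential with a density, so it does not apply to geometric disorder.

### New results

Put $k_*=\max(1,\min\{k:p_k>0\})$. Let $\lambda_0=(\sqrt{k_*}-1)^2$ for $L$, and $\lambda_0=(\sqrt{k_*}-1)^2/(k_*+1)$ for $\mathcal L$.

**Theorem A.** *Let the offspring law be arbitrary, with $1<d<\infty$.*

1. *Almost surely on survival, $L$ and $\mathcal L$ have a.c. spectrum. More precisely, $\lambda_0$ is the bottom of the essential spectrum, and*
$$\lim_{\varepsilon\downarrow0}\varepsilon^{-1}|\Sigma\cap(\lambda_0,\lambda_0+\varepsilon)|=1.$$
2. *If $p_0=0$ and $H=\mathcal L$, then $\Sigma=\sigma_{\rm ess}(\mathcal L)=[\lambda_0,2-\lambda_0]$.*

**Theorem B.** *Let $H=A$.*

1. *If $p_0=0$, then $|\Sigma\cap(-\delta,\delta)|>0$ for every $\delta>0$.*
2. *If the offspring law is Poisson with $d\ge5/2$, or binomial with $d\ge3.1$, then $|\Sigma|>0$.*
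3. *For the Poisson law, $|[-d,d]\setminus\Sigma|\le Cd^{2/3}$ with an absolute constant $C$.*

Here $p_1$ may be arbitrarily close to $1$ in Theorems A and B(1), so sparse branching alone does not destroy a.c. spectrum. An infinite percolation cluster on a regular tree differs from finitely many Galton–Watson trees by a finite-rank perturbation. Hence, **for the Laplacian, a.c. spectrum appears exactly at the classical percolation threshold**, in contrast with [BO].

On the Poisson tree, Theorem A finds a.c. spectrum inside the Lifshitz tail established in [HMT]. Theorem B shows that the threshold for $A$ is below $e$, and that the a.c. spectrum extends far beyond $2\sqrt d$. We do not claim that $5/2$ and $3.1$ are optimal, or that singular spectrum is absent. Leaves are known to create eigenvalues.

To state the underlying criterion, replace $A$ by the unitarily equivalent operator $-A$. For the three operators put, respectively,
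$$b_N(z)=-z,\qquad b_N(z)=N+1-z,\qquad b_N(z)=(N+1)(1-z).$$
Write $N_v$ for the number of children of $v$, $\bar v$ for its parent and $|v|$ for its generation. Let $G(x,y;z)$ be the kernel of $(\operatorname{diag}(b_{N_v}(z))-A)^{-1}$. For $\operatorname{Im}z>0$ define
$$\gamma_x(z)=G(o,\bar x;z),\qquad \varphi(z)=\limsup_{n\to\infty}\frac1n\log\mathbb E\sum_{|x|=n}|\gamma_x(z)|.$$
Let $\mathcal B$ be the set of real $E$ such that
$$|b_{k+\ell}(E)-\ell/b_0(E)|<2\sqrt k \tag{1.1}$$
for some $k\ge1$ and $\ell\ge0$ with $p_{k+\ell}>0$. We allow $\ell>0$ only if $p_0>0$, and omit the fraction if $\ell=0$. Let $\omega_z$ be harmonic measure on $\mathbb R$ seen from $z$.

**Theorem C.**

1. *For $\operatorname{Im}z>0$, we have $\varphi(z)\le\omega_z(\Sigma\cup\mathcal B^c)\log d$.*
2. *For almost every $E\in\mathcal B$, we have $E\in\Sigma$ if and only if $\liminf_{\eta\downarrow0}\varphi(E+i\eta)>0$.*

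Let $k^*=\sup\{k:p_k>0\}$. For the adjacency operator, $\mathcal B\supset(-2\sqrt{k^*},2\sqrt{k^*})$ and $\|A\|\le2\sqrt{k^*}$. So in that case Theorem C determines $\Sigma$ completely.

The idea of testing the stability of a real Green function comes from [AAT], and the role of resonances and of $\ell^1$ sums comes from [AW]. Two further ingredients are needed. The first is that branching by itself gives a real Green function an absolutely continuous law (Section 3). Our scale-by-scale Gaussian approximation there is in the spirit of [Ki]. The second converts positive speed of the random walk into growth of the $\ell^1$ sums (Section 5).

## 2. Preliminaries

Let $\tilde H$ be obtained from $H$ by giving the root degree $N_o+1$ in $D$. Then $G$ is the resolvent kernel of $\tilde H$, divided by $\sqrt{(N_x+1)(N_y+1)}$ in the case of $\mathcal L$. Since $H-\tilde H$ has finite rank, the two operators have the same essential spectrum and unitarily equivalent a.c. parts.

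Let $T_v$ be the subtree rooted at $v$, and let $g_v(z)$ be the analogue of $G(o,o;z)$ for $T_v$. It is the Stieltjes transform of a positive measure of mass at most $1$. The standard tree identities are
$$g_v=\Big(b_{N_v}-\sum_{\bar w=v}g_w\Big)^{-1},\qquad \gamma_x=\prod_{v<x}g_v,\qquad \operatorname{Im}g_v\ge|g_v|^2\sum_{\bar w=v}\operatorname{Im}g_w. \tag{2.1}$$
The product runs over the strict ancestors of $x$. The inequality is an equality at real energies.

We use the weak-type bound for Stieltjes transforms of positive measures:
$$\Big|\Big\{E:\sup_{\eta>0}\Big|\int\frac{d\mu(t)}{t-E-i\eta}\Big|>s\Big\}\Big|\le\frac{C\mu(\mathbb R)}s. \tag{2.2}$$
Call $E$ *regular* if all $g_v(E+i0)$ exist almost surely and
$$\mathbb E\sup_{0<\eta\le1}\big(|g_o(E+i\eta)|^{1/2}+|g_o(E+i\eta)|^{-1/2}\big)<\infty. \tag{2.3}$$
Almost every $E$ is regular. The positive moment follows from (2.2) and Fubini's theorem, and the negative moment then follows from (2.1).

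At a regular energy, $g_o$ is real exactly when $g_w$ is real for every child $w$ of $o$. The probability of this event is therefore a fixed point of the offspring generating function. The event contains extinction, so it either has probability one or coincides with extinction.

Let $\Sigma$ be the set of regular energies of the second kind. If $g_o$ is real, so are all $g_v$. Each $G(x,x)$ is a real rational function of the energy and finitely many $g_v$. Hence $\Sigma$ is an essential support of the a.c. spectrum, almost surely on survival.

For a path $o=x_0,\dots,x_n=x$, put
$$a_l=b_{N_{x_{l-1}}}-\sum_{\bar w=x_{l-1},\ w\ne x_l}g_w,\qquad M(a)=\begin{pmatrix}0&1\\-1&a\end{pmatrix},\qquad M_x=M(a_1)\cdots M(a_n).$$
By (2.1),
$$M_x\binom{g_x}{1}=\gamma_x^{-1}\binom{g_o}{1}. \tag{2.4}$$

Let $\hat N$ have law $(kp_k/d)$. Let $\hat a$ be $b_{\hat N}$ minus a sum of $\hat N-1$ independent copies of $g_o$. Let $\hat M_n$ be a product of $n$ independent copies of $M(\hat a)$. The branching property gives, for $f\ge0$ and an independent copy $T'$ of $T$,
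$$\mathbb E\sum_{|x|=n}f(M_x,T_x)=d^n\,\mathbb Ef(\hat M_n,T'). \tag{2.5}$$

**Lemma 1.** *For $|x|\ge2$ define $\tau_x^{-1}=(-i,1)M_x(i,1)^{\mathsf T}$. Then $\tau_x$ is analytic in the upper half-plane and $|\tau_x|\le1$. For a constant $C_z$ depending only on $z$,*
$$C_z^{-1}|\gamma_x(z)|\le|\tau_x(z)|\le C_z|\gamma_x(z)|.$$
*If $M_x$ is real, then $|\tau_x|\le\|M_x\|^{-1}$.*

*Proof.* Let $J(\xi',\xi)$ be the tridiagonal matrix with diagonal $a_1-\xi',a_2,\dots,a_n-\xi$ and off-diagonal entries $-1$. Its determinant is $(-\xi',1)M_x(\xi,1)^{\mathsf T}$. Thus $\tau_x^{-1}=\det J(i,i)$ and $\gamma_x^{-1}=\det J(0,g_x)$.

For $\xi,\xi'$ in the closed upper half-plane we have $\operatorname{Im}J\le-\operatorname{Im}z$, so $\|J^{-1}\|\le1/\operatorname{Im}z$. Also $|g_x|\le1/\operatorname{Im}z$. The determinant formula for rank-one perturbations, applied twice, gives the two-sided comparison.

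The vector $\psi=J(i,i)^{-1}e_1$ satisfies $\psi_n=\tau_x$ and $\operatorname{Im}\psi_1\ge|\psi_1|^2+|\psi_n|^2$. Hence $|\tau_x|\le1$. For real $M_x$, direct computation gives $|\tau_x|^{-2}=\|M_x\|_{\rm HS}^2+2$. ∎

For complex $a$ we have $\|M(a)\|^{-1}=R(|a|)$, where
$$R(t)=\tfrac12\big(\sqrt{t^2+4}-t\big)\ge(1+t)^{-1}.$$
Since $|\tau_x|\ge(2\|M_x\|)^{-1}$, Lemma 1 and (2.5) imply
$$\varphi(z)\ge\log\big(d\,\mathbb ER(|\hat a(z)|)\big). \tag{2.6}$$

## 3. A real Green function has a density

Fix a regular energy $E\notin\Sigma$. Write $X_v=g_v(E+i0)\in\mathbb R$ and $X=X_o$. In this section probabilities are conditional on survival, and $\rho$ is the law of $X$. Constants may depend on $E$ and $(p_k)$.

**Proposition 2.** *If $\rho$ is not a point mass, then it is absolutely continuous.*

For a dyadic interval $I$ with $\rho(I)>0$, let $\rho_I=\rho(\,\cdot\mid I)$. If $I$ has length $2^{-j}$, call it *thin* when $\operatorname{Var}\rho_I<4^{-j}j^{-C_0}$.

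**Lemma 3.** *Suppose $\rho$ is not a point mass. If $C_0$ is large enough, the thin intervals of length $2^{-j}$ have total $\rho$-mass $O(j^{-3})$.*

*Proof.* Follow the ray that always passes to the first child with an infinite subtree. Letting matrices act as Möbius maps, we get
$$X=Q_nX^{(n)},\qquad Q_n=M(\alpha_1)\cdots M(\alpha_n).$$
The $\alpha_l$ are i.i.d., and $X^{(n)}$ has law $\rho$ and is independent of $\alpha_1,\dots,\alpha_n$. The same holds at bounded stopping times.

By (2.3), $\mathbb E|\alpha_1|^{1/2}<\infty$. Moreover $\alpha_1$ is not constant, because with positive probability a second child survives. For such Schrödinger matrices, the theorems of Furstenberg, Le Page and Guivarc'h (see [BL, BQ]) give $c>0$ with
$$\mathbb P(\|Q_n\|\le e^{cn})\le Ce^{-cn},\qquad \sup_{\xi_0}\rho\{\xi:\delta(\xi,\xi_0)\le s\}\le Cs^c. \tag{3.1}$$
Here $\delta(\xi,\xi')=|\xi-\xi'|/\sqrt{(1+\xi^2)(1+\xi'^2)}$ is the projective distance.

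For $Q\in SL_2(\mathbb R)$ with most contracted direction $\xi_Q$, the singular value decomposition gives
$$\frac{\delta(\xi,\xi')}{\|Q\|^2}\le\delta(Q\xi,Q\xi')\le\frac1{\|Q\|^2\,\delta(\xi,\xi_Q)\,\delta(\xi',\xi_Q)}. \tag{3.2}$$

Put $\beta=3/c$. Let $n$ be the first time that $\|Q_n\|^2\ge2^jj^{2\beta+13}$, capped at $j^2$. Outside an event of probability $O(j^{-3})$, the threshold is reached and $\|M(\alpha_l)\|\le j^{10}$ for all $l\le j^2$. Thus, with probability $1-O(j^{-3})$,
$$2^jj^{2\beta+13}\le\|Q_n\|^2\le2^jj^{2\beta+33},\qquad |X|\le j^6,\qquad \delta(X^{(n)},\xi_{Q_n})\ge j^{-\beta}.$$
Given $Q_n$, the upper bound in (3.2) confines all such values of $X$ to at most two dyadic intervals of length $2^{-j}$.

Let $m_I$ be the mean of $\rho_I$, and put $s=2^{-j}j^{-3\beta-33}$. For either of the two intervals, $|X-m_I|\le s$ forces $X^{(n)}$ into a projective ball of radius $j^{-\beta}$, by the lower bound in (3.2). Writing $I(X)$ for the interval containing $X$, we get from (3.1)
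$$\mathbb P(|X-m_{I(X)}|\le s)=O(j^{-3}).$$
Take $C_0=6\beta+67$. By Chebyshev's inequality, this event has conditional probability at least $1-1/j$ on each thin interval. The lemma follows. ∎

*Proof of Proposition 2.* Let $\mathcal N_s$ be the centered Gaussian density with standard deviation $s$. Put $r=2^{-j}$ and $k_j=\mathcal N_r-\mathcal N_{r/2}$. It suffices to prove
$$\|\rho*k_j\|_1=O(j^{-2}), \tag{3.3}$$
because then $\rho*\mathcal N_{2^{-j}}$ converges in $L^1$. For large $j$ set
$$h=rj^{-2},\qquad m=\lfloor j^{1/3}\rfloor,\qquad K=(2d)^{2m},\qquad j_0=\lceil2j/3\rceil.$$
Note that $K^m=2^{o(j)}$.

**Step 1: linearization.** Let $\mathcal S$ be the set of vertices in generation $m$ with infinite subtrees. Let $\mathcal F_1$ reveal:

- the first $m$ generations and the set $\mathcal S$;
- the value $X_x$ for every $x\notin\mathcal S$ in generation $m$;
- the dyadic interval of length $2^{-j_0}$ containing $X_x$, for every $x\in\mathcal S$.

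Given $\mathcal F_1$, the recursion expresses $X$ as a rational function $\Psi$ of the independent variables $(X_x)_{x\in\mathcal S}$. These variables range over a known box.

Let $\mathcal G\in\mathcal F_1$ be the following event. The first $m$ generations contain at most $K$ vertices, and at some point of the box all recursively computed values at vertices $|v|<m$ have modulus in $[K^{-1},K]$. By (2.3) and Markov's inequality, $\mathbb P(\mathcal G^c)=O(2^{-m})$.

Work on $\mathcal G$, and perturb that point by complex numbers of modulus at most $\varepsilon_0=(2K^3)^{-m}$. Inductively, the values in generation $l$ change by at most $(2K^3)^{-l}$. Indeed, each denominator in generation $l-1$ then changes by at most $K(2K^3)^{-l}\le1/(2K)$, and inversion multiplies this change by at most $2K^2$. So $\Psi$ is holomorphic on this polydisc, and all computed values have modulus in $[(2K)^{-1},2K]$.

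Let $(\xi_x)$ be the lower corner of the box. Since $2^{-j_0}/\varepsilon_0=2^{-2j/3+o(j)}$, Cauchy's estimate gives
$$\Big|X-\Psi(\xi)-\sum_{x\in\mathcal S}W_x(X_x-\xi_x)\Big|\le CK(2^{-j_0}/\varepsilon_0)^2\le h. \tag{3.4}$$
Here $W_x=\partial_x\Psi(\xi)$ is the product of the squares of the computed values at the strict ancestors of $x$. It is $\mathcal F_1$-measurable and lies in $[(2K)^{-2m},(2K)^{2m}]$.

**Step 2: equalizing the summands.** Choose integers $j_x$ with $h/2<W_x2^{-j_x}\le h$. Then $j_0\le j_x\le2j$. Let $\mathcal F_2$ reveal in addition the dyadic interval of length $2^{-j_x}$ containing $X_x$. Given $\mathcal F_2$, the variables
$$Y_x=W_x\big(X_x-\mathbb E[X_x\mid\mathcal F_2]\big)$$
are independent, centered and bounded by $h$. Let $\sigma^2$ be the sum of their conditional variances.

By Lemma 3, the points that lie in no thin interval of length at most $2^{-j_0}$ form a set of $\rho$-mass at least $1/2$. Each $X_x$ in this set contributes at least $\frac14h^2(2j)^{-C_0}$ to $\sigma^2$. Given $\mathcal S$, the number of such $x$ is binomial with success probability at least $1/2$.

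The surviving vertices form a Galton–Watson tree whose offspring number satisfies $N^*\ge1$ and $\vartheta:=\mathbb E(1/N^*)<1$. Convexity of $t\mapsto1/t$ gives $\mathbb E|\mathcal S|^{-1}\le\vartheta^m$. Since $\vartheta^{-m}$ grows faster than every power of $j$, the event $\mathcal G\cap\{\sigma\ge j^4h\}$ has probability $1-O(j^{-2})$. This event belongs to $\mathcal F_2$.

**Step 3: smoothing.** We use the Berry–Esseen theorem in Wasserstein distance [CGS]: a sum of independent centered variables with total variance $\sigma^2$ is within distance $C\sigma^{-2}\sum\mathbb E|Y_x|^3$ of $\mathcal N_\sigma$. Here this bound is at most $Ch$.

By (3.4), on the event of Step 2 the conditional law of $X$ is within Wasserstein distance $Ch$ of a translate of $\mathcal N_\sigma$. We have $\|k_j'\|_1\le C/r$ and $\|\mathcal N_\sigma*k_j\|_1\le Cr/\sigma$. Therefore
$$\|\operatorname{Law}(X\mid\mathcal F_2)*k_j\|_1\le Ch/r+Cr/\sigma=O(j^{-2})$$
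on that event. Elsewhere the norm is at most $2$. Taking expectations proves (3.3). ∎

**Remark.** For $H=L$, the energy $0$ is regular and $X=1/(1+\mathcal C)$, where $\mathcal C$ is the effective conductance from $o$ to infinity. So $\mathcal C$ has an absolutely continuous law on survival whenever the offspring law is not deterministic. This question was raised in [LPP3].

## 4. Proof of Theorem C

**Proposition 4.** *For every regular $E\in\mathcal B\setminus\Sigma$ outside a countable set,*
$$\sup_n d^n\,\mathbb E\|\hat M_n(E+i0)\|^{-1}<\infty.$$

*Proof.* **Step 1: $\rho$ has full support.** Choose $k,\ell$ as in (1.1). With positive probability, the children of the root are $\ell$ leaves and $k$ surviving vertices. The values at the latter can all be arbitrarily close to any given point of $\operatorname{supp}\rho$. Hence the support of $\rho$ in the projective line is invariant under
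$$\xi\longmapsto\big(b_{k+\ell}(E)-\ell/b_0(E)-k\xi\big)^{-1}.$$
By (1.1) this map is elliptic. Its trace is a nonconstant rational function of $E$, so outside a countable set it is conjugate to an irrational rotation. Thus $\rho$ has full support. By Proposition 2 it is absolutely continuous.

**Step 2: resonances.** The law of $\hat a$ now dominates an absolutely continuous measure with full support. The product $M(a_1)M(a_2)M(a_3)$ equals
$$\begin{pmatrix}-a_2&a_2a_3-1\\1-a_1a_2&a_1a_2a_3-a_1-a_3\end{pmatrix}.$$
This defines a diffeomorphism from $\{a_2\ne0\}$ onto a dense open subset of $SL_2(\mathbb R)$. So the law of $\hat M_3$ has full support and a nonzero component that is absolutely continuous with respect to Haar measure.

Convolving two bounded pieces of this component shows that the law of $\hat M_6$ dominates a nonzero bounded continuous density. Convolving once more shows that the law of $\hat M_9$ dominates a continuous, everywhere positive density.

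Fix a real unit vector $u$. The set $\{B:\|B\|\le4,\ \|Bu\|\le1/3\}$ has positive Haar measure independent of $u$. Under Haar measure on this set, the direction of $Bu$ is uniform.

For any $Q\in SL_2(\mathbb R)$, unit vectors $u'$ within angle $\|Q\|^{-1}$ of the most contracted direction satisfy $\|Qu'\|\le\sqrt2$. Write $\hat M_{n+9}=\hat M_nB$ with $B$ an independent copy of $\hat M_9$. Since $\sqrt2/3<1/2$, we obtain
$$q_{n+9}\ge c\,\mathbb E\|\hat M_n\|^{-1},\qquad\text{where }q_n=\inf_u\mathbb P(\|\hat M_nu\|<1/2), \tag{4.1}$$
and $c>0$ does not depend on $n$.

**Step 3: $d^nq_n\le1$.** For $z=E+i\eta$ put
$$t_v=\frac{\operatorname{Im}g_v}{1+|g_v|^2}>0,\qquad u_v=\frac{(g_v,1)^{\mathsf T}}{\sqrt{1+|g_v|^2}}.$$
By (2.1) and (2.4),
$$t_o\ge t_x/\|M_xu_x\|^2. \tag{4.2}$$

Fix $n$ and $\varepsilon\in(0,1)$. Choose $s_\eta$ with $\mathbb P(t_o>s_\eta)\le\varepsilon\le\mathbb P(t_o\ge s_\eta)$. Mark each vertex $x$ of generation $n$ with $t_x>s_\eta$. Break ties at $t_x=s_\eta$ independently, so that each vertex is marked with probability exactly $\varepsilon$.

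Let $V$ be the number of marked vertices, and $U$ the number of marked vertices with $\|M_xu_x\|<1$. By (4.2), $U\ge1$ implies $t_o>s_\eta$. Therefore
$$\varepsilon\ge\mathbb P(U\ge1)\ge\mathbb EU-\mathbb E(V-1)_+.$$

As $\eta\downarrow0$, the matrices $M_x$ and vectors $u_x$ converge almost surely to real limits. By dominated convergence, the expected number of $x$ for which the limiting norm is below $1/2$ but $\|M_xu_x\|\ge1$ tends to zero. The mark and the limit of $u_x$ depend only on $T_x$ and the tie-breaking variable. Hence (2.5) gives
$$\liminf_{\eta\downarrow0}\mathbb EU\ge\varepsilon d^nq_n.$$

Given the size $Z_n$ of generation $n$, the variable $V$ is binomial with parameters $Z_n$ and $\varepsilon$, whatever the value of $\eta$. Since $\mathbb EZ_n<\infty$, dominated convergence gives $\mathbb E(V-1)_+=o(\varepsilon)$. Letting $\eta\downarrow0$ and then $\varepsilon\downarrow0$ proves $d^nq_n\le1$. Together with (4.1), this proves the proposition. ∎

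### Proof of Theorem C(1)

Put $S_n(E)=\max\big(1,\mathbb E\sum_{|x|=n}|\tau_x(E+i0)|\big)\le d^n$. Since $\tau_x$ is bounded and analytic, subharmonicity and Jensen's inequality give
$$|\tau_x(z)|\le\exp\Big(\int\log S_n\,d\omega_z\Big)\int\frac{|\tau_x(E+i0)|}{S_n(E)}\,d\omega_z(E).$$
Sum over $x$, take expectations, and use Lemma 1:
$$\varphi(z)\le\limsup_n\int\frac1n\log S_n\,d\omega_z.$$
The integrand lies in $[0,\log d]$. By Proposition 4, Lemma 1 and (2.5), it tends to zero almost everywhere on $\mathcal B\setminus\Sigma$. The claim follows by dominated convergence. ∎

### Proof of Theorem C(2)

For almost every $E\in\mathcal B\setminus\Sigma$, we have $\omega_{E+i\eta}(\Sigma\cup\mathcal B^c)\to0$. Part (1) therefore gives the "if" direction.

Now let $E\in\Sigma$. Evaluate all $g_v$ at $E+i0$ and put $Y_v=\operatorname{Im}g_v$. Define a random ray $o=x_0,x_1,\dots$ by passing from $v$ to a child $w$ with probability
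$$\pi(w)=\frac{Y_w}{\sum_{\bar w'=v}Y_{w'}}=\frac{|g_v|^2Y_w}{Y_v}. \tag{4.3}$$
A similar Markov chain is used in [AS]. We first find a stationary law for the sequence $(T_{x_n})$.

Let $T'$ be an independent copy of $T$, with root value $g'$ and $Y'=\operatorname{Im}g'$. Put
$$\Theta(T,T')=\frac{Y_oY'}{|1-g_og'|^2}\le\frac14,$$
with $\Theta=0$ if the numerator vanishes. Let $\mathbb Q$ have density proportional to $\mathbb E[\Theta\mid T]$. This density is bounded, and positive on survival.

For a child $w$ of $o$, (2.1) gives
$$\Theta\,\pi(w)=\frac{Y'Y_w}{\big|b_{N_o}-g'-\sum_{\bar w'=o}g_{w'}\big|^2}.$$
This is symmetric under exchanging $T'$ and $T_w$. Since $\Theta$ is also symmetric in $T,T'$, every bounded $f$ satisfies
$$\mathbb E\Big[\Theta\sum_w\pi(w)f(T_w)\Big]=\mathbb E[\Theta f(T')]=\mathbb E[\Theta f(T)].$$
So $\mathbb Q$ is stationary.

The entropy $\mathsf h=-\mathbb E_{\mathbb Q}\log\pi(x_1)$ is at most $\mathbb E_{\mathbb Q}\log N_o<\infty$. It is positive because two children survive with positive probability. By (4.3) and (2.3), $\log Y_{x_1}-\log Y_o$ is integrable. It is a difference of identically distributed variables, so truncation shows that its mean is zero. Hence $\mathbb E_{\mathbb Q}\log|g_o(E+i0)|=-\mathsf h/2$.

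For nonreal $z$, Jensen's inequality and stationarity give
$$\mathbb E\sum_{|x|=n}|\gamma_x(z)|\ge c\,\mathbb E_{\mathbb Q}\frac{|\gamma_{x_n}(z)|}{\pi(x_1)\cdots\pi(x_n)}\ge c\exp\big(n\mathsf h+n\,\mathbb E_{\mathbb Q}\log|g_o(z)|\big).$$
By (2.3) and dominated convergence, $\liminf_{\eta\downarrow0}\varphi(E+i\eta)\ge\mathsf h/2>0$. ∎

## 5. Proof of Theorem A

We first check that $\tilde H\ge\lambda_0$ on every subtree. This is clear if $k_*=1$. Otherwise, sum the inequality
$$2|\psi(\bar w)\psi(w)|\le k_*^{-1/2}|\psi(\bar w)|^2+k_*^{1/2}|\psi(w)|^2$$
over edges to obtain $A\le\operatorname{diag}(N_v/\sqrt{k_*}+\sqrt{k_*})$. Since $N_v\ge k_*$, this gives the bound for both Laplacians.

Next, $\mathcal B$ contains an interval $(\lambda_0,\lambda_0+\delta)$. If $p_0=0$, take $(k,\ell)=(k_*,0)$ in (1.1). If $p_0>0$, take $k=1$ and any $\ell$ with $p_{1+\ell}>0$. The function $b_{1+\ell}(E)-\ell/b_0(E)$ equals $2$ at $E=0$ and is strictly decreasing there.

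### Proof of part (1)

**Step 1: positive speed.** Simple random walk on $T$ has positive speed, almost surely on survival [LPP1, LPP2]. Attach a parent $\bar o$ to the root and start the walk at $o$. For $|x|=n$, let $\Gamma_x$ be the probability, given $T$, that the walk first reaches generation $n$ at $x$, by time $C_1n$, without having visited $\bar o$.

Conditioned on avoiding $\bar o$ forever, this walk has a law equivalent to that of the walk on $T$, which visits $o$ finitely often. So for $C_1$ large,
$$c_n:=\mathbb E\sum_{|x|=n}\Gamma_x\ge c>0\qquad\text{for all }n.$$

For $\varepsilon>0$, the Green function $\gamma_x(-\varepsilon)$ is at least the sum, over walks from $o$ to $\bar x$, of the products of $1/b_{N_v}(-\varepsilon)$ along the walk. Since $b_N(-\varepsilon)\le(1+\varepsilon)(N+1)$,
$$\gamma_x(-\varepsilon)\ge(1+\varepsilon)^{-C_1n}\,\Gamma_x. \tag{5.1}$$

**Step 2: a harmonic minorant of $\varphi$.** On $\mathbb C\setminus[\lambda_0,\infty)$ define
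$$F_n(z)=\frac1{nc_n}\,\mathbb E\sum_{|x|=n,\ \Gamma_x>0}\Gamma_x\Big(\sum_{v<x}\log g_v(z)-\log\Gamma_x\Big).$$
Jensen's inequality gives
$$\operatorname{Re}F_n(z)\le\frac1n\log\Big(c_n^{-1}\,\mathbb E\sum_{|x|=n}|\gamma_x(z)|\Big). \tag{5.2}$$
Using (5.1), (5.2) and $g_v(-s)\le1/s$, we get for $s>0$
$$-C_1s\le F_n(-s)\le\log(d/s)+O(1/n).$$

Each $\log g_v$ is real on $(-\infty,\lambda_0)$ and has imaginary part in $(0,\pi)$ on the upper half-plane. Averaging their Herglotz representations shows that $F_n$ is well defined and that
$$F_n(z)=F_n(-1)+\int_{\lambda_0}^\infty\Big(\frac1{t-z}-\frac1{t+1}\Big)\xi_n(t)\,dt,\qquad 0\le\xi_n\le1.$$

Pass to a subsequence along which $F_n(-1)$ converges and $\xi_n\to\xi$ weak-$*$ in $L^\infty$. The limit $F$ has the same representation, with density $\xi$. It satisfies $F(-s)\ge-C_1s$, and $\operatorname{Re}F\le\varphi$ on the upper half-plane. Also $\xi\ne0$, because $F(-s)\to-\infty$ as $s\to\infty$.

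By Theorem C, almost every $E\in\mathcal B$ with $\operatorname{Re}F(E+i0)>0$ belongs to $\Sigma$. It remains to show that such energies have density one to the right of $\lambda_0$.

**Step 3: boundary values.** Translate so that $\lambda_0=0$. The bound $F(-s)\ge-C_1s$ persists because $F$ is increasing below $\lambda_0$. In particular $F(0-)\ge0$.

Suppose $F(0-)=0$. Then
$$\frac{F(z)}z=\int_0^\infty\frac{\xi(t)\,dt}{t(t-z)},\qquad 0<\kappa:=\int_0^\infty\frac{\xi(t)}{t^2}\,dt\le C_1.$$
For small $\varepsilon$ and $0<E<\varepsilon$, the range $t>2\varepsilon$ contributes at least $\kappa/2$. The remainder is the Stieltjes transform of a measure of mass
$$\int_0^{2\varepsilon}\frac{\xi(t)}t\,dt\le2\varepsilon\int_0^{2\varepsilon}\frac{\xi(t)}{t^2}\,dt=o(\varepsilon).$$
By (2.2), its modulus is below $\kappa/2$ outside a set of measure $o(\varepsilon)$.

Suppose instead that $F(-s)>0$ for some $s>0$. For almost every $E\in(0,\varepsilon)$,
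$$\operatorname{Re}F(E+i0)\ge K_\varepsilon-\Big|\int_0^{2\varepsilon}\frac{\xi(t)\,dt}{t-E-i0}\Big|,$$
where
$$K_\varepsilon=F(-s)-\frac{2\varepsilon}s+\int_{2\varepsilon}^\infty\Big(\frac1t-\frac1{t+s}\Big)\xi(t)\,dt.$$
For small $\varepsilon$ we have $K_\varepsilon\ge F(-s)/2$. By (2.2), the exceptional set has measure at most $CK_\varepsilon^{-1}\int_0^{2\varepsilon}\xi$. If $\int_0^1\xi(t)\,dt/t<\infty$, then $\int_0^{2\varepsilon}\xi=o(\varepsilon)$. Otherwise $K_\varepsilon\to\infty$. In either case the exceptional set has measure $o(\varepsilon)$.

This proves the density statement. Together with $\tilde H\ge\lambda_0$, it identifies $\lambda_0$ as the bottom of the essential spectrum. ∎

### Proof of part (2)

Since $T$ is bipartite, $\lambda_0\le\tilde H\le2-\lambda_0$. The open interval between these bounds lies in $\mathcal B$. By Theorem C, it suffices to prove $\liminf_{\eta\downarrow0}\varphi(E+i\eta)>0$ when $1-E=\cos\theta$, with $\theta\in(0,\pi)$ and $\theta/\pi$ irrational.

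Put $\psi(v)=G(o,v;E+i\eta)$ and $\psi(\bar o)=1$. Define $e_v>0$ by
$$e_v^2=|\psi(\bar v)-\cos\theta\,\psi(v)|^2+\sin^2\theta\,|\psi(v)|^2.$$
This expression is symmetric in $\psi(\bar v)$ and $\psi(v)$. For a child $w$ of $v$, the vector $(\psi(w)-\cos\theta\,\psi(v),\ \sin\theta\,\psi(v))$ therefore has norm $e_w$. By the eigenvalue equation, these vectors sum to
$$\big(\cos\theta\,\psi(v)-\psi(\bar v)-i\eta(N_v+1)\psi(v),\ \ N_v\sin\theta\,\psi(v)\big).$$
The triangle inequality gives
$$\Lambda_v:=\frac{\sum_{\bar w=v}e_w}{e_v}\ge\Big(1-\frac{2\eta}{\sin\theta}\Big)\Big(1+(N_v^2-1)\sin^2\theta\,\frac{|\psi(v)|^2}{e_v^2}\Big)^{1/2}. \tag{5.3}$$

Choose a random path $x_0=o,x_1,\dots$ by selecting each child $w$ with probability proportional to $e_w$. With $\mathbf E$ denoting expectation over this path,
$$\sum_{|x|=n}e_x=e_o\,\mathbf E\prod_{l<n}\Lambda_{x_l}. \tag{5.4}$$
We show that a positive fraction of the steps gain a fixed factor in (5.3).

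Call $v$ *branching* if $N_v\ge2$. For $s\in(0,1)$, the expected number of vertices in generation $n$ with fewer than $\delta n$ branching strict ancestors is at most $s^{-\delta n}(p_1+sd)^n$. Choose $s$ and then $\delta>0$ so that this tends to zero, and work on the event that there are no such vertices. Every path of length $n$ then contains at least $\delta n/2-1$ *close pairs*: consecutive branching vertices at distance at most $2/\delta$.

Let $(v,v')$ be a close pair at distance $l$, and let $w$ follow $v$ on the path. Between $v$ and $v'$, the function $\psi$ solves the free one-dimensional recursion. A solution with $\eta=0$ and $\psi(v)=0$ has $|\psi(v')|/e_{v'}=|\sin l\theta|/\sin\theta>0$. By continuity there is $\kappa\in(0,\delta/16)$ such that, for all small $\eta$,
$$|\psi(v)|\le\kappa e_w\quad\Longrightarrow\quad|\psi(v')|\ge\kappa e_{v'}. \tag{5.5}$$

Say that a branching vertex $v$ *gains* if $N_v|\psi(v)|\ge\kappa^2e_v$. At such a vertex the square root in (5.3) is at least $1+c$, with $c>0$ independent of $\eta$.

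If a branching vertex $v$ does not gain, call a step to a child $w$ *exceptional* when $|\psi(v)|>\kappa e_w$. For small $\eta$ we have $\Lambda_v\ge1/2$. So the conditional probability of an exceptional step is at most
$$\frac{N_v|\psi(v)|}{\kappa\Lambda_ve_v}\le2\kappa.$$

By (5.5), each close pair contains a gaining vertex or begins with an exceptional step. For large $n$, the expected number of gaining vertices is therefore at least
$$\tfrac12(\delta n/2-1-2\kappa n)\ge\delta n/8.$$
Finally, $e_o\ge\sin\theta$ and $e_x\le(1+1/\eta)|\gamma_x|$. Jensen's inequality in (5.4) yields
$$\varphi(E+i\eta)\ge\log(1-2\eta/\sin\theta)+\tfrac\delta8\log(1+c).$$
The right side has a positive limit as $\eta\downarrow0$. ∎

## 6. Proof of Theorem B

At $z=i\eta$ we have $g_v=iy_v$, where
$$y_v=(\eta+S_v)^{-1}>0,\qquad S_v=\sum_{\bar w=v}y_w.$$
We drop the subscript at the root.

### Proof of part (1)

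We claim that for every $K>1$, all sufficiently small $\eta$ and all $u\ge\eta$,
$$\mathbb E\frac{N-1}{u+S}\ge K\eta\,\mathbb E\frac1{u+S}. \tag{6.1}$$

Put $q=\mathbb E[u/(u+y)]$. Since $N\ge1$, the right side is at most $K\eta q/u$. Fix $k\ge2$ with $p_k>0$. The inequality $u/(u+\sum y_l)\ge\prod u/(u+y_l)$ shows that the left side is at least $p_kq^k/u$. This proves (6.1) when $p_kq^{k-1}\ge K\eta$.

In the remaining case $q<(K\eta/p_k)^{1/(k-1)}$. The first child $w$ of the root satisfies $y\le1/y_w$, so $\mathbb P(y\le1)\ge1/2$. The left side of (6.1) is therefore at least $p_k2^{-k}/(u+k)$. This suffices for small $\eta$, because
$$K\eta q(u+k)/u\le Kq(\eta+k)\longrightarrow0$$
uniformly in this case. The claim follows.

Put $\psi(x)=|G(o,x;i\eta)|$ and $s_n=\mathbb E\sum_{|x|=n}\psi(x)$. By the Schur complement formula, $\psi(x)=\beta_x/(u_x+S_x)$, where $\beta_x>0$ and $u_x\ge\eta$ depend only on the tree outside $T_x$. Also
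$$\sum_{\bar w=v}\psi(w)+\eta\psi(v)=\psi(\bar v).$$
Sum this identity over generation $n+1$ and apply (6.1):
$$s_{n+2}+\eta s_{n+1}=\mathbb E\sum_{|x|=n}N_x\psi(x)\ge(1+K\eta)s_n.$$

Let $\lambda>0$ solve $\lambda^2+\eta\lambda=1+K\eta$. Then $s_{n+1}+(\lambda+\eta)s_n$ grows by a factor of at least $\lambda$ at each step. Since $\psi(x)\le|\gamma_x|/\eta$,
$$\varphi(i\eta)\ge\log\lambda=\tfrac12(K-1)\eta+O(\eta^2).$$
As $K$ is arbitrary, $\varphi(i\eta)/\eta\to\infty$.

On the other hand, $(-2,2)\subset\mathcal B$. If $\Sigma\cap(-\delta,\delta)$ were null, Theorem C(1) would give $\varphi(i\eta)\le C_\delta\eta$, a contradiction. ∎

### Proof of part (2)

Take $\eta=0.7$, $m_0=0.67$ and $m=\mathbb Ey$. The value $y$ is a separately concave function of the independent variables $1/y_w$, which have mean $\eta+dm$. For the Poisson law, Jensen's inequality gives
$$m\le\Phi_d(m):=\mathbb E\Big(\eta+\frac{N}{\eta+dm}\Big)^{-1},\qquad N\sim\operatorname{Poisson}(d). \tag{6.2}$$
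This also holds for a binomial law of mean $d$, which is dominated by the Poisson law in convex order.

For $d=5/2$ we have $1/(\eta+dm_0)=8/19$. In the table, the third column is rounded up and the fourth is rounded down.

| $n$ | $\mathbb P(N=n)$ | $(0.7+8n/19)^{-1}$ | $R(0.7+0.67n)$ |
|---|---|---|---|
| 0 | .08208 | 1.4286 | .7094 |
| 1 | .20521 | .8921 | .5271 |
| 2 | .25652 | .6485 | .4084 |
| 3 | .21376 | .5094 | .3290 |
| 4 | .13360 | .4195 | .2736 |
| 5 | .06680 | .3565 | .2334 |
| 6 | .02783 | .3100 | .2031 |
| 7 | .00994 | .2742 | .1795 |

For $n>7$, bound the third column by $.2742$ and the fourth below by $0$. At $d=5/2$ this gives
$$\Phi_d(m_0)<0.669,\qquad d\,\mathbb ER(\eta+m_0N)>\tfrac52\cdot0.401>1. \tag{6.3}$$

Both inequalities persist for larger $d$. For the first, $N/d$ decreases in convex order while $d/(\eta+dm_0)$ increases. For the second,
$$d\,\mathbb ER(\eta+m_0N)=\mathbb E\big[N\,R(\eta-m_0+m_0N)\big].$$
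The last integrand increases with $N$, because $tR(t)$ is increasing and $\eta\ge m_0$.

The function $\Phi_d$ is concave and $\Phi_d(0)>0$. So (6.2) and (6.3) imply $m<m_0$ whenever $d\ge5/2$.

In the Poisson case, $\hat N-1$ is again Poisson with mean $d$. Since $R$ is convex and decreasing, (2.6) and (6.3) give $\varphi(i\eta)>0$. Here $\mathcal B=\mathbb R$, so Theorem C(1) gives $|\Sigma|>0$.

In the binomial case, $\mathbb E(\hat N-1)\le d$, so (2.6) gives $\varphi(i\eta)\ge\log(dR(0.7+0.67d))$. This is positive for $d\ge3.1$, because then $0.7+0.67d<d-1/d$, and $R(d-1/d)=1/d$. Since $\mathcal B$ is now bounded, we need a version of Theorem C(1) on $\Omega=\widehat{\mathbb C}\setminus I$, where $I=[-2\sqrt{k^*},2\sqrt{k^*}]$.

Let $\zeta$ be the Stieltjes transform of the semicircle law on $I$. In the notation of Lemma 1, put $\tilde\tau_x=1/\det J(\zeta,\zeta)$. This is the Green function between the ends of the path after a complete $k^*$-ary tree has been attached at each end, replacing $T_x$ at the lower end. The resulting tree has degrees at most $k^*+1$. So $\tilde\tau_x$ is analytic on $\Omega$ and bounded by $1/\operatorname{dist}(z,I)$.

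The proof of Lemma 1 also gives $|\tilde\tau_x|\le1/|\operatorname{Im}\zeta|$, and it compares $|\tilde\tau_x(i\eta)|$ with $|\gamma_x(i\eta)|$. Put $\chi=(1-k^*\zeta^2)^2$, which is bounded on $\Omega$ and vanishes to first order at the ends of $I$. The two bounds together show that $|\chi\tilde\tau_x|\le C$ on $\Omega$. For real $M_x$ and $E$ in the interior of $I$, we have $|\tilde\tau_x|\le C_E\|M_x\|^{-1}$, by Lemma 1 after a real change of basis sending $\zeta$ to $i$.

Now repeat the proof of Theorem C(1) with $\chi\tilde\tau_x$ and the harmonic measure of $\Omega$ seen from $i\eta$. That measure is absolutely continuous on $I$, and the interior of $I$ lies in $\mathcal B$. So $|\Sigma|=0$ would force $\varphi(i\eta)\le0$. Hence $|\Sigma|>0$. ∎

### Proof of part (3)

Write $\hat a(z)=-z-\hat S(z)$. The function $\hat S$ is the Stieltjes transform of a measure whose total mass has mean $d$. By (2.2),
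$$\int_{\mathbb R}\mathbb P\big(|\hat S(E+i0)|>d^{2/3}\big)\,dE\le Cd^{1/3}.$$
So the probability is at most $d^{-1/3}$ outside a set of energies of measure $Cd^{2/3}$. For regular $E$ outside this set with $|E|\le d-3d^{2/3}$, (2.6) gives
$$\liminf_{\eta\downarrow0}\varphi(E+i\eta)\ge\log\frac{d-d^{2/3}}{1+d-2d^{2/3}}>0.$$
Since $\mathcal B=\mathbb R$, Theorem C shows that almost every such $E$ belongs to $\Sigma$. ∎
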